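\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfE}{\mathbf E}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\bfW}{\mathbf W}
\newcommand{\sfP}{\mathsf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fra}{\mathfrak a}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{{\rm d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

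\title{Critical Behavior of the Two-Dimensional Discrete\\ Gaussian Free Field with Disordered Pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, at distance $h$ from the critical point, the quenched free energy of the two-dimensional discrete Gaussian free field with disordered pinning is $\exp(-\Theta(1/(h|\log h|)))$ and the typical height of the field is of order $1/(h|\log h|)$. This proves a conjecture of Lacoin and identifies a logarithmic correction to it.
\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Setup}
This work concerns a two-dimensional discrete Gaussian free field (DGFF) which collects a random reward or penalty at every site where it is close to zero. As the mean reward decreases to a critical value, the field detaches from this wall. Near the transition, the contacts with the wall are extreme values of the field. They come in clusters, whose sizes are governed by ballot-type events like those studied by Gufler and Louidor~\cite{GuL}. We use this structure to determine the critical behavior of the model.

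Let $\Lambda_N:=\{1,\dots,N\}^2$ and let $\bfP_N$ be the law of the DGFF $\phi$ on $\Lambda_N$ with zero boundary conditions. As in~\cite{GuL}, its covariance is the Green function of the simple random walk killed outside $\Lambda_N$. Fix $b,\beta>0$. A site $x$ is a \emph{contact} if $\delta_x:=1_{[-b,b]}(\phi(x))$ equals $1$. The \emph{disorder} is an i.i.d.\ family $\omega=(\omega_x)$ of law $\bbP$. We assume that $\omega_0$ is not constant, that $\bbE\omega_0^2<\infty$ and that $\bbE\rme^{2\beta\omega_0}<\infty$. With $\xi_x:=\rme^{\beta\omega_x}/\bbE\rme^{\beta\omega_0}$ and $h\in\bbR$, set
\begin{equation}
Z_N:=\bfE_N\prod_{x\in\Lambda_N}(\rme^h\xi_x)^{\delta_x}\,,\qquad
\mu_N(\rmd\omega,\rmd\phi):=\frac1{Z_N}\prod_{x\in\Lambda_N}(\rme^h\xi_x)^{\delta_x}\,\bfP_N(\rmd\phi)\bbP(\rmd\omega)\,.
\end{equation}
Thus under $\mu_N$ the disorder has law $\bbP$ and, given the disorder, $\phi$ follows the quenched Gibbs measure. The free energy is
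\begin{equation}
F(h):=\lim_{N\to\infty}N^{-2}\,\bbE\log Z_N\,.
\end{equation}
For the existence of this limit see~\cite{CM}; our bounds apply to the upper and lower limits in any case.

Without disorder, $F(h)$ is of order $h/\sqrt{|\log h|}$ as $h\downarrow0$ (see~\cite{Lac}). In dimensions three and higher, Giacomin and Lacoin~\cite{GL18,GL22} proved that disorder makes the free energy quadratic and that the field sits at a height of order $\sqrt{|\log h|}$. In two dimensions, Lacoin~\cite{Lac} showed that the critical point is $h=0$ and that
\begin{equation}
\label{e:lac}
\exp(-h^{-20})\le F(h)\le\exp(-|\log h|^{3/2})
\end{equation}
for small $h>0$ (his model is the case $b=2$). He conjectured that $\log(1/F(h))=h^{-1+o(1)}$. To our knowledge, \eqref{e:lac} is the best published estimate.

In what follows, $c,C$ are positive finite constants which may vary between uses. They may depend on $b$, $\beta$, the law of $\omega_0$ and parameters declared as fixed. We write $f\lesssim f'$ for $f\le Cf'$, and $f\asymp f'$ if also $f'\lesssim f$.

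\subsection{Main results}
Set $K_h:=1/(h|\log h|)$. Our first result gives the order of the essential singularity.
\begin{thm}
\label{t:F}
There exist $c,C,h_0\in(0,\infty)$ such that for all $h\in(0,h_0)$,
\begin{equation}
\exp\Big(-\frac{C}{h|\log h|}\Big)\le F(h)\le\exp\Big(-\frac{c}{h|\log h|}\Big)\,.
\end{equation}
\end{thm}

The same scale describes the field itself.
\begin{thm}
\label{t:H}
There exist $c,C,h_0\in(0,\infty)$ such that for all $h\in(0,h_0)$,
\begin{equation}
\limsup_{N\to\infty}\frac1{N^2}\sum_{x\in\Lambda_N}\mu_N\Big(|\phi(x)|\notin[cK_h,\,CK_h]\Big)\le\rme^{-cK_h}\,.
\end{equation}
\end{thm}

{\bf Remarks.}
\begin{enumerate}
\item \emph{Contact density.} By convexity, the one-sided derivatives of $F$ at $h$ lie between $F(h)/h$ and $F(2h)/h$. The density of contacts therefore also obeys the bounds of Theorem~\ref{t:F}.
\item \emph{Origin of the logarithm.} The following heuristics are not used in the proofs. A cluster of $n$ contacts needs a patch of favorable disorder whose probability is $\rme^{-\Theta(n)}$. At contact density $\rme^{-K}$, the field must therefore avoid clusters with $n\gg K$. Cluster sizes have a tail of order $1/n$, as is suggested by results on branching Brownian motion~\cite{CHL}. Avoiding the large clusters thus costs $1/K$, while the others earn $h\log K$. The two balance at $K\asymp K_h$.
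\item \emph{The constant.} We expect $K_h^{-1}\log F(h)$ to converge, but we do not prove this.
\end{enumerate}

\subsection{Proof outline}
Let $\bfQ_N$ be the \emph{planted} law, of density $\prod_x\xi_x^{\delta_x}$ with respect to $\bbP\otimes\bfP_N$. Under it $\phi$ is a DGFF and, given $\phi$, the $\omega_x$ are independent, with a tilted law at the contacts and the original law elsewhere. Write $\Ent$ for relative entropy. If $\mu$ is any law of $(\phi,\omega)$ whose $\omega$-marginal is $\bbP$, then $\Ent(\mu|\mu_N)\geq0$ reads
\begin{equation}
\label{e:var}
\bbE\log Z_N\ge h\,\mu\Big(\sum_x\delta_x\Big)-\Ent(\mu|\bfQ_N)\,,\qquad\text{with equality for }\mu=\mu_N\,.
\end{equation}
We show that, at entropy $\rme^{-\Theta(K)}$ per site, the best possible number of contacts per unit of entropy is of order $K\log K$.

The main tool is a version of the concentric decomposition of~\cite{BL,GuL} in which the harmonic averages of the field around a site form an exact Brownian motion. Under any law of small entropy this remains approximately true. Ballot estimates then yield inequalities between the distributions of the height at different scales.

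For the upper bound we construct a statistic of the disorder which is rarely large under $\bbP$, but which grows linearly in the number of contacts under $\bfQ_N$. Since the disorder has law $\bbP$, the field must avoid clusters that would make it large, and we compute the entropy this costs. Penalizing atypical disorder is the idea behind the change of measure in~\cite{Lac}; the statistic and its analysis here are different.

For the lower bound we start from a shifted massive field, as in~\cite{GL18,Lac}. We forbid large clusters at a bounded cost per correlation volume. The entropy estimates then show that such a volume still contains order $K\log K$ contacts.

\subsection*{Paper outline}
Section~\ref{s:dec} introduces the decomposition and the barrier estimates. Section~\ref{s:ent} treats laws of small entropy. The two bounds in Theorem~\ref{t:F} are proved in Sections~\ref{s:ub} and~\ref{s:lb}, and Theorem~\ref{t:H} in Section~\ref{s:height}. Two lemmas whose proofs follow known patterns are left to the appendices.

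\section{Reduction to a Brownian motion}
\label{s:dec}
After fixing notation (Subsection~\ref{ss:not}), we describe the decomposition (Subsection~\ref{ss:conc}) and state the barrier estimates (Subsection~\ref{ss:bar}).

\subsection{General notation}
\label{ss:not}
The potential kernel satisfies $\fra(x)=g\log|x|+c_0+O(|x|^{-2})$ with $g=2/\pi$. For this and other standard facts on Green functions and harmonic functions we refer to~\cite[Chapters~4 and~6]{LL}. Set
\[
\alpha:=2/\sqrt g\,,\qquad A(v):=\rme^{\alpha^2v/2}=\rme^{\pi v}\,,\qquad r(v):=\rme^{(v-c_0)/g}\,.
\]
Then $r(v)^2\asymp A(v)$ and $r(v+1)/r(v)\in(4.8,4.9)$. Let $B_v(x)$ be the set of sites at $\ell^\infty$-distance at most $r(v)/8$ from $x$. Let $\cX_0:=\bbZ^2$ and $\cX_j:=\lceil5r(j)\rceil\bbZ^2$ for $j\ge1$. A center $x=0$ is omitted from the notation. We write $\gamma_u$ for the centered Gaussian density of variance $u$, $\sfP_u$ for convolution with $\gamma_u$, and $\|\cdot\|$ for the supremum norm. Throughout, $K$ is a large integer and
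\[
t:=\log K\,.
\]

The \emph{entropy inequality} is $\mu(X)\le\Ent(\mu|\mu')+\log\mu'(\rme^X)$. If $q\geq 0$ is a quadratic form in independent standard Gaussians with eigenvalues at most $\lambda$, then
\begin{equation}
\label{e:quad}
\log\bfE\rme^{q/4\lambda}\le\bfE q/2\lambda\,.
\end{equation}

\subsection{Concentric decomposition}
\label{ss:conc}
We extend $\phi$ along the edges by Brownian bridges to obtain the free field on the cable graph~\cite{Lup}. Given its values outside an open set $U$, this field is the sum of their harmonic extension and an independent free field on $U$, with covariance $G_U$. Extend $\fra$ linearly along edges and let
\[
D_v(x):=\{z:\ \fra(z-x)<v\}\,,\qquad v\ge0\,.
\]
This set lies between the discs of radii $r(v)\pm C$ about $x$. We have $G_{D_v}(0,z)=(v-\fra(z))^+$, and $G_{D_v}(z,z)=v+O(1)$ for $|z|\le 7r(v)/8$.

Let $H_v^x$ be the harmonic extension of $\phi$ from $\partial D_v(x)$ to $D_v(x)$, and put
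\[
S_v(x):=H^x_v(x)\,,\qquad S_0(x):=\phi(x)\,,\qquad\zeta_v(x):=S_v(x)-\alpha v\,.
\]
For the free field on a domain containing $D_{u'}(x)$, and for $u\le u'$,
\begin{equation}
\label{e:cov}
\Cov\big(\phi(z),S_u(x)-S_{u'}(x)\big)=(u'-\fra(z-x))^+-(u-\fra(z-x))^+\,.
\end{equation}
This vanishes outside $D_{u'}(x)$ and is constant on $\overline{D_u(x)}$. Hence:
\begin{enumerate}
\item[(I)] $S(x)$ is a standard Brownian motion run backwards in time. Its increments on $[u,u']$ are independent of the pair formed by the field outside $D_{u'}(x)$ and the field $\phi-S_u(x)$ on $\overline{D_u(x)}$.
\end{enumerate}
By Girsanov's theorem, for a functional $\Phi$ of the path $\zeta(x)$ on $[u,u']$,
\begin{equation}
\label{e:gir}
A(u'-u)\,\bfE\big[\Phi\,\big|\,\zeta_{u'}\big]=\bfW\big[\rme^{\alpha(\zeta_u-\zeta_{u'})}\Phi\big]\,,
\end{equation}
where under $\bfW$ the path is a driftless Brownian motion run backwards from $\zeta_{u'}$.

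Let $\osc_vf:=\sup_{|z|\le r(v)/2}|f(z)-f(0)|$; for $H^x_v$ this is taken around $x$. If $f$ is harmonic in $D_u$ and $u$ is large, its gradient on the disc of radius $3r(u)/4$ is at most $C/r(u)$ times its root mean square on the disc of radius $7r(u)/8$. For the free field, $H_u-H_{u+1}$ is centered with bounded variance on the latter disc. Jensen's inequality therefore gives, for large $v$ and $j\ge0$,
\begin{equation}
\label{e:osc}
\bfP\big(\osc_v(H_{v+j}-H_{v+j+1})>s\big)\le2\rme^{-cs^2A(j)}\,.
\end{equation}

For $H$ harmonic in $D_v$, let $\bfP^{v,H}$ be the law of $H$ plus the free field on $D_v$, and let $\bfQ^{v,H}$ be the corresponding planted law. If $\osc_vH$ is bounded, then under $\bfP^{v,H}$ the variables $S_{v-1}(x)-H(0)$ and $\osc_kH^x_k$ are tight, uniformly in $x\in B_v$ and large integers $k\le v-1$. This follows by applying the gradient bound to $H^x_{v-1}-H$ and summing~\eqref{e:osc}.

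\subsection{Barrier estimates}
\label{ss:bar}
A Brownian bridge of length $n$ between $z,z'>0$ stays positive with probability $1-\rme^{-2zz'/n}$. For curved barriers we use the following estimates, which go back to Bramson~\cite{Bra} and are contained in~\cite[Proposition~C.8]{GuL}. Let $(X_i)_{i=0}^n$ be a standard Gaussian random walk bridge from $z\geq0$ to $z'\ge0$, and $\wedge_i:=\min(i,n-i)$. For fixed $C'$,
\begin{equation}
\label{e:ballot}
\bfP\big(X_i\ge-C'\wedge_i^{1/4}\ \forall i\big)\lesssim\frac{(1+z)(1+z')}n\,,\qquad
\bfP\big(X_i\ge\wedge_i^{1/4}\ \forall i\big)\gtrsim\frac{zz'}n\,,
\end{equation}
where the second bound requires $z,z'\ge1$, $zz'\le\sqrt n$ and $n$ large.

The next lemma collects the moment estimates that we need. Its proof is in Appendix~\ref{s:mom}. Let
\[
\kappa(z,n):=(1+z)(1+n+z^2)^{-3/2}\,,\qquad\text{so that}\quad\sum_{n\geq0}\kappa(z,n)\lesssim1\,,\quad\kappa(t,n)\lesssim t^{-2}\,.
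\]
\begin{lem}
\label{l:mom}
Fix $M,C_*$. Let $v,k\ge0$ be integers with $v-k$ large, and let $\osc_vH\le M$. Let $s:[0,v]\to\bbR$ satisfy $|s(u)-s(u')|\le\log(1+|u-u'|)$. Put
\[
z_u(x):=\zeta_u(x)+s(u)\,,\quad\zeta_*:=H(0)-\alpha v\,,\quad z_*:=\zeta_*+s(v)\,,\quad\theta_j:=\rme^{-\alpha\zeta_*-\alpha s(j)}\kappa(z_*,v-j)\,,
\]
and assume that $z_*\ge0$. Then, with a constant depending only on $M$,
\begin{equation}
\label{e:m1}
\bfP^{v,H}\big(z_u(x)\le0\text{ for some }x\in B_v,\ u\in[0,v-1]\big)\lesssim\sum_{j=0}^v\theta_j\,.
\end{equation}
Let moreover $f\ge0$ satisfy $\sum_{i\ge0}\kappa(i,n)\sup_{z\in[i,i+1]}f(z-s(k))\le C_*\kappa(t,n)$ for all $n$, and let
\[
W_x:=\rme^{-\alpha\zeta_k(x)}f(\zeta_k(x))\,1\{z_u(x)\ge0\text{ for all }u\in[k,v-1]\}\,.
\]
Then, summing over $x,x'\in\cX_k\cap B_v$, for all $j>k$ larger than an absolute constant $j_0$,
\begin{align}
\label{e:m2}
\sum_x\bfE^{v,H}W_x&\lesssim\rme^{-\alpha\zeta_*}(1+z_*)^2\kappa(t,v-k)\,,\\
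\label{e:m3}
\sum_{r(j)\le|x-x'|<r(j+1)}\bfE^{v,H}W_xW_{x'}&\lesssim\theta_j\,\rme^{2\alpha s(j)}\kappa(t,j-k)^2\,.
\end{align}
\end{lem}

\section{Laws of small entropy}
\label{s:ent}
In this section $\mu$ is an arbitrary law of $(\phi,\omega)$. We localize its entropy (Subsection~\ref{ss:loc}), compare its height distributions at different scales (Subsection~\ref{ss:heights}) and control oscillations (Subsection~\ref{ss:flat}).

\subsection{Local entropy}
\label{ss:loc}
Let $\Lambda_N'$ be the set of sites at distance at least $\sqrt N$ from $\Lambda_N^{\rm c}$. We only use scales $v$ with $r(v)\le\sqrt N/2$. Let $\nu$ be the law of the configuration under $\mu$, seen from a uniform point of $\Lambda'_N$. Let $\nu^v$ be obtained from $\nu$ by resampling $(\phi,\omega)$ in $D_v$ according to $\bfQ^{v,H_v}$. Set
\[
\rho:=\nu(\delta_0)\,,\qquad\cE:=\Ent(\mu|\bfQ_N)/|\Lambda'_N|\,,\qquad\cE_K:=\cE+\rme^{-K}\,.
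\]
Note that $\nu^{u'}(f(S_u))=\nu(\sfP_{u'-u}f(S_{u'}))$ for $u\le u'$.

\begin{lem}
\label{l:loc}
As laws of $\phi$ on $\overline{D_v}$ and $\omega$ in $D_v$, we have $\Ent(\nu|\nu^v)\lesssim A(v)\cE$. Consequently, every function $\Phi\ge0$ of these variables satisfies
\begin{equation}
\label{e:hel}
\big|\sqrt{\nu(\Phi)}-\sqrt{\nu^v(\Phi)}\big|\lesssim\sqrt{\|\Phi\|A(v)\cE}\,.
\end{equation}
\end{lem}
\begin{proof}
Let $X$ be a bounded function of these variables and let $X':=X-\log\bfQ^{v,H_v}(\rme^X)$. Split $\Lambda'_N$ into $O(A(v))$ classes, within each of which the sets $D_v(x)$ are disjoint. By the Markov property, the exponential of the sum of the translates of $X'$ over one class has $\bfQ_N$-mean $1$. Applying the entropy inequality to each class gives $\nu(X')\lesssim A(v)\cE$. By Jensen's inequality, $\nu(X)-\log\nu^v(\rme^X)\lesssim A(v)\cE$, and we take the supremum over $X$. Finally, \eqref{e:hel} follows from the triangle inequality in $L^2$, since relative entropy dominates the squared Hellinger distance.
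\end{proof}

Iterating~\eqref{e:hel}, we see that if $0\le f_{i+1}\le\sfP_1f_i$ for $0\le i<n$, then
\begin{equation}
\label{e:tr}
\nu\big(f_n(S_{v+n})\big)\lesssim\nu\big(f_0(S_v)\big)+\cE\Big(\sum_{i<n}\sqrt{A(v+i)\|f_i\|}\Big)^2\,.
\end{equation}

\subsection{The distribution of the height}
\label{ss:heights}
The first lemma says that a low height at a large scale produces contacts, unless entropy is spent to prevent this.
\begin{lem}
\label{l:fw}
For integers $v\ge1$ and $y\ge0$,
\begin{equation}
\label{e:crude}
\nu\big(S_v\in[y,y+1]\big)\lesssim v^4\rme^{Cy/v}\big(A(v)\cE+\rme^{y^2/2v}(\rho+\cE)\big)\,.
\end{equation}
The same holds for real $y\geq 0$. If $v$ is large and $2\alpha^{-1}\log v\le d\le v^{1/4}$, then
\begin{equation}
\label{e:sharp}
\nu\big(\zeta_v\in[-d,-d+1]\big)\lesssim A(v)\Big(\cE+\frac{v^{3/2}}{d\,\rme^{\alpha d}}\,\rho\Big)\,.
\end{equation}
\end{lem}
\begin{proof}
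In both cases we apply~\eqref{e:tr}. We let $f_i$ be the probability, as a function of $S_i$, that the Brownian motion $S$ stays above a barrier at the times $i,i-1,\dots,0$ and ends in $[0,b\wedge1]$.

For~\eqref{e:crude} the barrier at time $i$ is $\lambda i-1$, with $\lambda:=y/v$. A Gaussian tail bound gives
\[
A(i)\|f_i\|\lesssim\rme^{C\lambda}\rme^{(\alpha^2-\lambda^2)i/2}\le\rme^{C\lambda}\big(1+A(v)\rme^{-y^2/2v}\big)\,.
\]
By the formula for the bridge, $f_v\gtrsim v^{-3/2}\rme^{-y^2/2v-\lambda}$ on $[y,y+1]$. This yields~\eqref{e:crude}.

For~\eqref{e:sharp} we require
\[
\zeta_i\ge\ell_i:=-\frac d4-\frac{3d}4\,\frac iv+\min(i,v-i)^{1/4}-1\,.
\]
Put $\Theta:=d\,\rme^{\alpha d}v^{-3/2}$. By~\eqref{e:gir} and~\eqref{e:ballot}, $A(v)f_v\gtrsim\Theta$ when $\zeta_v\in[-d,-d+1]$. For $i\le v/2$ we have $\ell_i\ge-d/4+i^{1/4}/4-1$. Since $\rme^{\alpha d/4}\lesssim\Theta$, formula~\eqref{e:gir} gives $A(i)\|f_i\|\lesssim\Theta\rme^{-\alpha i^{1/4}/4}$. For $i\ge v/2$, lower the barrier to the constant $-d-1$ and use the upper bound in~\eqref{e:ballot}. This gives
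\[
A(i)\|f_i\|\lesssim\Theta\sup\big\{(1+z)\rme^{-\alpha z}:z\ge(v-i)^{1/4}\big\}\,.
\]
The squared sum in~\eqref{e:tr} is therefore $O(\Theta)$, and~\eqref{e:sharp} follows.
\end{proof}

In the opposite direction, the distribution of the height cannot grow much faster than $\rme^{\alpha\zeta}$. To express this, define the measure
\[
m_v(I):=A(v)^{-1}\nu\big(\rme^{-\alpha\zeta_v};\,\zeta_v\in I\big)\,.
\]
\begin{lem}
\label{l:bw}
For $R\ge2$, $0\le v\le K$ and $N$ large,
\[
\int_0^\infty\rme^{-2\zeta/R}\,m_v(\rmd\zeta)\lesssim m_v([0,R])+R^3\rme^{\alpha R}\cE_K\,.
\]
\end{lem}
\begin{proof}
Choose $[y,y+1]\subset[0,R]$ with $m_v([y,y+1])\lesssim m_v([0,R])/R$. Put $\theta:=\alpha+1/R$. For an integer $z\ge1$, let $I':=\alpha v+y+[0,1]$ and $I:=I'+z$. We claim that, with $\Lambda:=C(1+z/R)\rme^{\theta z}$,
\begin{equation}
\label{e:har}
\nu(S_v\in I)\lesssim\Lambda\big(\nu(S_v\in I')+R^2\rme^{\alpha R}A(v)\cE_K\big)\,.
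\end{equation}
The lemma follows on multiplying by $A(v)^{-1}\rme^{-\alpha(y+z)-2z/R}$ and summing over $z$.

Let $\ell(s):=\alpha v+y-R+\theta s$. Let $f_s$, resp.\ $f_s'$, be the density at time $s$ of a Brownian motion with initial density $1_I$, resp.\ $\Lambda1_{I'}$, killed on the line $\ell$. Comparing with the free heat kernel above the line gives
\begin{equation}
\label{e:sup}
\|f_s\|+\|f'_s\|\lesssim\Lambda\rme^{\alpha R-\theta^2s/2}\,.
\end{equation}
Let $p,p'$ be the densities of the two killing times. From initial distance $x$ the killing time has density $x(2\pi s^3)^{-1/2}\rme^{-(x-\theta s)^2/2s}$. The ratio of this expression at $x$ and at $x'\le x$ is at most $(x/x')\rme^{\theta(x-x')}$, so $p\le p'$ if the constant in $\Lambda$ is large. By the strong Markov property,
\[
\sfP_1f_i-f_{i+1}=\int_i^{i+1}\gamma_{i+1-s}(\cdot-\ell(s))\,p(s)\,\rmd s\ \in\ [0,\ \sfP_1f'_i-f'_{i+1}]\,.
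\]
Now define
\[
T_n:=\nu\big(f_n(S_{v+n})\big)+\sum_{i<n}\nu\big((\sfP_1f_i-f_{i+1})(S_{v+i+1})\big)\,,
\]
and $T'_n$ likewise. Adding the same nonnegative number to two numbers brings their square roots closer. Hence~\eqref{e:hel} and~\eqref{e:sup} bound $|\sqrt{T_{i+1}}-\sqrt{T_i}|$, and its primed version, by $C(\Lambda\rme^{\alpha R}A(v)\cE)^{1/2}\rme^{-\alpha i/2R}$. These bounds sum to $O(R)(\Lambda\rme^{\alpha R}A(v)\cE)^{1/2}$. Since $T_K\le T'_K+\|f_K\|$ and $\|f_K\|\lesssim\Lambda\rme^{\alpha R}\rme^{-K}$, we obtain~\eqref{e:har}.
\end{proof}

\subsection{Oscillations}
\label{ss:flat}
We must show that the field is usually flat, even on a very rare event for its height.
\begin{lem}
\label{l:flat}
There is $M_0$ such that for $M\ge M_0$, $C\le v\le2t^2$, Borel sets $I$ and $N$ large,
\[
\nu\big(S_v\in I,\ \osc_vH_v>M\big)\le\rme^{-cM^2}\nu(S_v\in I)+Ct^3M^{-2}A(v)\cE_K\,,
\]
and $\rme^{-cM_0^2}\le1/2$.
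\end{lem}
\begin{proof}
Let $n:=\lceil t\rceil$ and $M_j:=(2^{-j}+1/n)M/8$. The event in question implies either $\osc_vH_{v+n}>M/2$ or one of the events
\[
E_j:=\{S_v\in I,\ \osc_v(H_{v+j}-H_{v+j+1})>M_j\}\,,\qquad0\le j<n\,.
\]
Under $\nu^{v+j+1}$ the two conditions in $E_j$ are independent, by~(I) and the Markov property. By~\eqref{e:osc}, the second has probability at most $2\rme^{-2\lambda_j}$, with $\lambda_j:=cM_j^2A(j)$. The entropy inequality for $\lambda_j1_{E_j}$, Lemma~\ref{l:loc} and~\eqref{e:hel} give
\[
\lambda_j\nu(E_j)\le CA(v+j)\cE+2\rme^{-\lambda_j}\nu^{v+j+1}(S_v\in I)\le CA(v+j)\cE+4\rme^{-\lambda_j}\nu(S_v\in I)\,.
\]
As $\lambda_j\gtrsim M^2(\rme^\pi/4)^j$ and $M_j\ge M/8n$, summing over $j$ gives a bound of the desired form.

Next let $q_x$ be the Dirichlet energy of $H^x_{v+n}$ in the disc of radius $3r(v+n)/4$ about $x$. The mean value property for the gradient shows that $\osc_vH_{v+n}>M/2$ implies $q_0>\tau:=cM^2A(n)$. We have $\bfE_Nq_x\lesssim1$. Indeed, enlarging $\Lambda_N$ to a set $D_u(x)$ only increases this mean, and there we can sum the gradient bounds for the independent fields $H^x_{l}-H^x_{l+1}$.

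If the sets $D_{v+n}(x)$, $x\in\cS$, are disjoint, then $\sum_{\cS}q_x$ is bounded by the Dirichlet form, by the Dirichlet principle. So~\eqref{e:quad} gives $\bfP_N(q_x>\tau\ \forall x\in\cS)\le\rme^{-2c'\tau|\cS|}$ for some $c'>0$. Expanding the product over subsets,
\[
\bfE_N\exp\Big(c'\tau\sum_{x\in\cS}1\{q_x>\tau\}\Big)\le(1+\rme^{-c'\tau})^{|\cS|}\,.
\]
Apply the entropy inequality to each of $O(A(v+n))$ classes, as in Lemma~\ref{l:loc}. Since $A(n)\ge K^3$, we get $\nu(q_0>\tau)\lesssim A(v+n)\cE/\tau+\rme^{-c'\tau}\lesssim M^{-2}A(v)\cE_K$.
\end{proof}

\section{The free energy upper bound}
\label{s:ub}
The purpose of this section is the following inequality.
\begin{prop}
\label{p:ub}
Suppose that $\mu$ has $\omega$-marginal $\bbP$ and is invariant under $\phi\mapsto-\phi$. If $K$ is large and $N\ge N_0(K)$, then $\rho\lesssim K\log K\,(\cE+\rme^{-K})$.
\end{prop}
We first construct a statistic which detects contacts (Subsection~\ref{ss:test}). We use it to bound the height distribution at scale $t^2$ (Subsection~\ref{ss:det}), and then conclude (Subsection~\ref{ss:concl}). Translating $\nu$ by a fixed vector changes it by $o(1)$ in total variation as $N\to\infty$. Such errors are absorbed into $\cE_K$ without mention.

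\subsection{A local test}
\label{ss:test}
\begin{lem}
\label{l:test}
Fix $M$. For every large integer $k$ there are functions $0\le T(\phi,\omega)\le\bar T(\omega)$ of the sites in the disc of radius $r(k)/4$ with the following properties. The value of $T$ is at most $C$ times the number of contacts in this disc, $\bbE\rme^{\bar T}\le1+\rme^{-k^3}$, and
\begin{equation}
\label{e:test}
\bfQ^{k,H}(T)\gtrsim A(k)\gamma_k(H(0))\qquad\text{whenever }\osc_kH\le M\,,\ |H(0)|\le\alpha k+\sqrt k\,.
\end{equation}
\end{lem}
\begin{proof}
\emph{Construction.} Let $w$ be a large integer and $\sigma:=c_1/\sqrt w$, with $c_1$ small. Until the last step, constants do not depend on $w$, and $k$ is large in terms of $w$. Call $x\in\cX_w\cap B_k$ \emph{dense} if at least a fraction $\sigma$ of $B_w(x)$ consists of contacts. Choose $q$ such that the tilted probability of $\{\omega_0>q\}$ exceeds $p:=\bbP(\omega_0>q)$, say by $\Delta>0$. Put
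\[
X_x:=4\Delta\sigma\sum_{x'\in B_w(x)}\big(1\{\omega_{x'}>q\}-p\big)-2\Delta^2\sigma^2|B_w|\,.
\]
By Hoeffding's lemma, $\bbE\rme^{X_x}\le1$. Under the planted law, given $\phi$, the mean of $X_x$ at a dense $x$ is at least $2\Delta^2\sigma^2|B_w|\gtrsim A(w)/w$.

Let $c_j(x)$ be a point of $\cX_j$ nearest to $x$. For $\cS\subset\cX_w\cap B_k$ let $L(\cS):=C_0\sum_{j=w}^k|c_j(\cS)|$. Given $c_{j+1}(\cS)$, there are at most $2^{C|c_{j+1}(\cS)|}$ possibilities for $c_j(\cS)$, and there are boundedly many for $c_k(\cS)$. Hence $\sum_{\cS\ne\emptyset}\rme^{-L(\cS)}\le1$ if $C_0$ is large. Define
\[
\bar T:=\max_{\cS}\Big(\sum_{x\in\cS}X_x-L(\cS)-k^3\Big)^+\,,
\]
and define $T$ in the same way, using only sets of dense points. All claims other than~\eqref{e:test} are now immediate.

\emph{Selecting points.} We may assume $H(0)\ge0$, since the construction is even in $\phi$. Write $\Theta:=A(k)\gamma_k(H(0))$. Let $k_0\asymp A(w)^{1/2}$ be a power of $2$, let $n$ range over the powers of $2$ in $[k_0,k/2]$, and put $d_n:=40\alpha^{-1}\log n$. Call $(j,c)$, with $w\le j\le n$ and $c\in c_j(\cX_w\cap B_k)$, an \emph{$n$-dip} if $|S_j(c)|\le\alpha j-d_n$. Let $\cS$ be the set of dense points $x$ such that, for every $n$, some $(j,c_j(x))$ is an $n$-dip.

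Given that $(j,c)$ is an $n$-dip, the event $|\phi(c)|\le1$ has probability at least of order $\gamma_j(\alpha j-d_n)\gtrsim j^{-1/2}A(j)^{-1}\rme^{\alpha d_n/2}$. Its unconditional probability is $O(\gamma_k(H(0)))$. So the expected number of $n$-dips is $O(n^{3/2-20}\Theta)$. For $n\le i\le4n$, the size of $c_i(\cS)$ is at most a constant times the number of $n$-dips. Summing over $n$,
\begin{equation}
\label{e:cost}
\bfE^{k,H}\big[L(\cS)+k^31\{\cS\ne\emptyset\}\big]\le C_0k_0\,\bfE^{k,H}|\cS|+Ck_0^{-15}\Theta\,.
\end{equation}

\emph{The size of $\cS$.} Fix $x$. Condition on the field outside $D_{k-1}(x)$ and on $S_w(x)$, and suppose that
\[
|S_{k-1}(x)-H(0)|+\osc_{k-1}H^x_{k-1}\le C\,,\qquad S_w(x)\in[0,1]\,.
\]
This event has probability at least $cA(w)^{-2}\gamma_k(H(0))$. By~(I), each $\phi(x')$ with $x'\in B_w(x)$ is conditionally Gaussian, with bounded mean and variance $w+O(1)$. It is thus a contact with probability at least $2\sigma$, if $c_1$ is small. Hence $x$ is dense with conditional probability at least $\sigma$.

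On $[w,k-1]$, the path $S(x)$ is a Brownian bridge whose slope is within $2/\sqrt k$ of some $\lambda\in[0,\alpha]$. On $[w,n+2]$, its density with respect to Brownian motion with drift $\lambda$ is bounded in $L^2$. For the latter process, suppose that $|S_{j+2}(x)|>\alpha j-2d_n$ for all integers $j\in[\sqrt n,n]$. Then its driftless part either stays above $-2d_n$ at all these times, or is below $-\alpha j/2$ at one of them. This has probability $O(n^{-1/4})$. For the bridge, the probability is therefore $O(n^{-1/8})$.

Moreover, $S_j(c_j(x))-S_{j+2}(x)$ has bounded variance, and by~\eqref{e:cov} its covariance with $S_w(x)-S_{k-1}(x)$ lies in $[0,2]$. Its conditional mean is thus bounded. So it exceeds $d_n$ in absolute value, for some $j\le n$, with probability $O(n\rme^{-cd_n^2})$. Altogether, $x\in\cS$ with conditional probability at least $\sigma-Ck_0^{-1/8}\ge\sigma/2$. Summing over $x$ gives $\bfE^{k,H}|\cS|\gtrsim\sigma A(w)^{-3}\Theta$.

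Finally, use $\cS$ in the definition of $T$. By~\eqref{e:cost},
\[
\bfQ^{k,H}(T)\ge\big(cA(w)/w-C_0k_0\big)\bfE^{k,H}|\cS|-Ck_0^{-15}\Theta\,.
\]
Since $k_0\asymp A(w)^{1/2}$, fixing $w$ large proves~\eqref{e:test}.
\end{proof}

\subsection{Detection of large clusters}
\label{ss:det}
From now on $k:=\lfloor t/10\rfloor$, so that $A(k)\le K^{1/3}$. We use Lemma~\ref{l:test} with a large constant $M_1\ge M_0$, and denote by $T_x$ the translate of $T$. Put
\[
Y_v:=\sum_{x\in\cX_k\cap B_v}T_x\,,\qquad\rme^{\alpha a}:=C_1Kt^2\,,
\]
where $C_1$ is a large constant. Note that $a\asymp t$. The translates of $\bar T$ are independent under $\bbP$, so for $v\le2t^2$,
\begin{equation}
\label{e:null}
\nu(Y_v>K)\le\rme^{-K}(1+\rme^{-k^3})^{CA(v)}\le2\rme^{-K}\,.
\end{equation}
Under the planted law this event is much more likely.
\begin{lem}
\label{l:det}
Let $v\in[t^2/2,t^2]$ be an integer, $\osc_vH\le M_0$ and $z_*:=H(0)-\alpha v+a\in[\log t,3a]$. Then $\bfQ^{v,H}(Y_v>K)\gtrsim\rme^{-\alpha z_*}$.
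\end{lem}
\begin{proof}
The constants in this proof do not depend on $C_1$. Call $x\in\cX_k\cap B_v$ \emph{good} if $\osc_kH^x_k\le M_1$ and $\zeta_k(x)\in[0,\sqrt k]$. Let $V$ be the sum of $k^{-1/2}\rme^{-\alpha\zeta_k(x)}$ over good points. Let $W\le V$ be the part of this sum for which the minimum of $z_u(x):=\zeta_u(x)+a$ over $u\in[k,v-1]$ lies in $[0,1]$.

If $M_1$ is large, the event $\{\osc_kH^x_k\le M_1,\ |S_{v-1}(x)-H(0)|\le M_1\}$ has probability at least $1/2$. By~(I) it is independent of the increments of $S(x)$ on $[k,v-1]$. By reflection, a Brownian motion started at $z\ge1$ has its minimum up to time $n$ in $[0,1]$ and ends at $z'\ge1$ with density $\gamma_n(z+z'-2)-\gamma_n(z+z')$. In our range this is at least $ct^{-2}$. So~\eqref{e:gir} gives
\[
\bfE^{v,H}W\gtrsim\rme^{\alpha(a-z_*)}t^{-2}=C_1K\rme^{-\alpha z_*}\,.
\]
Apply Lemma~\ref{l:mom} with $s\equiv a$ and $f=k^{-1/2}1_{[0,\sqrt k]}$. Here $\sum_j\theta_j\lesssim\rme^{-\alpha z_*}$ and $W_x\le1$, so~\eqref{e:m2} and~\eqref{e:m3} give $\bfE^{v,H}W^2\lesssim(C_1K)^2\rme^{-\alpha z_*}$. With $s\equiv a-1$, \eqref{e:m1} gives $\bfP^{v,H}(W>0)\lesssim\rme^{-\alpha z_*}$. For a small constant $\epsilon$, the event $\{W\le\epsilon C_1K\}$ thus carries at most half of the mean of $W$. By the Cauchy--Schwarz inequality,
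\[
\bfP^{v,H}(V>\epsilon C_1K)\gtrsim\rme^{-\alpha z_*}\,.
\]
Now condition on the field outside the disjoint sets $D_k(x)$. This determines $V$. The $T_x$ become independent, they are $O(K^{1/3})$, and by~\eqref{e:test} their means sum to at least $cV$. Fix $C_1$ so that $c\epsilon C_1\ge2$. Chebyshev's inequality then shows that $Y_v>K$ with conditional probability at least $1/2$ when $V>\epsilon C_1K$.
\end{proof}

We now derive two bounds on the height at the scale $v:=\lfloor t^2\rfloor$. Let
\[
z_0:=\frac{\log t}{2\alpha}\,,\qquad y_0:=\alpha v-a+z_0\,,
\]
and, with $\zeta:=|y|-\alpha v$,
\[
\chi_1(y):=t^{-1}\rme^{-\alpha\zeta-4\zeta^+/a}\,1\{|y|\ge y_0\}\,,\qquad\chi_2(y):=\min\big\{t,(y_0+1-|y|)^+\big\}\,.
\]
\begin{lem}
\label{l:chi}
We have $\nu(\chi_1(S_v))+K\nu(\chi_2(S_v))\lesssim A(v)\,(Kt\,\cE_K+\rho/t)$.
\end{lem}
\begin{proof}
By symmetry it suffices to treat $S_v\ge0$. Let $u\in[t^2/2,t^2]$ be an integer. By~\eqref{e:null} and~\eqref{e:hel}, $\nu^u(Y_u>K)\lesssim A(u)\cE_K$. Combine this with Lemma~\ref{l:det}, and remove the restriction on the oscillation by applying Lemma~\ref{l:flat} to each unit interval of heights. With $z_1:=2\log t$, the resulting errors sum to $O(t^3\rme^{-\alpha z_1}A(u)\cE_K)=O(A(u)\cE_K)$. We obtain
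\begin{equation}
\label{e:P}
m_u\big([-a+z_1,a]\big)\lesssim\rme^{\alpha a}\cE_K\,.
\end{equation}

\emph{Heights close to $\alpha v-a$.} Let $\tau:=\lceil\log^2t\rceil$ and $-20\log t\le z'\le z_0+1$. Let $p_i(z)$ be the probability that Brownian motion started at $z$ stays above $z'$ for time $i$ and ends in $[z_1,2z_1]$. By~\eqref{e:gir}, we may apply~\eqref{e:tr} between the scales $v-\tau$ and $v$ to the functions $A(v-\tau+i)^{-1}\rme^{-\alpha\zeta}p_i(\zeta+a)$ of $\zeta=\zeta_{v-\tau+i}$. Since $p_\tau(z)\gtrsim(z-z')/\log t$ on $[z',z_1]$, \eqref{e:P} yields
\[
\int_{-a+z'}^{-a+z_1}\frac{\zeta+a-z'}{\log t}\,m_v(\rmd\zeta)\lesssim\rme^{\alpha a}\big(1+\tau^2\rme^{-\alpha z'}\big)\cE_K\,.
\]
Taking $z'=z_0/2$ shows that~\eqref{e:P} holds for $u=v$ with $z_0$ in place of $z_1$. Together with Lemma~\ref{l:bw} for $R=a/2$, this gives $\nu(\chi_1(S_v))\lesssim t^{-1}\rme^{\alpha a}A(v)\cE_K$, as required. Taking $z'=z-1$ shows that
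\begin{equation}
\label{e:near}
\nu\big(\zeta_v+a\in[z,z+1]\big)\lesssim t^{2/3}A(v)\cE_K\,,\qquad-15\log t\le z\le z_0+1\,.
\end{equation}

\emph{Lower heights.} Let $v':=v-\lceil4\log t\rceil$ and $I:=[-\alpha v'+a,\alpha v'-a]$. We have $\sfP_{v-v'}1_I\gtrsim1_I$. For $y\in I$ we have $\rme^{y^2/2v'}\lesssim A(v')\rme^{-\alpha a}$. By~\eqref{e:hel} and~\eqref{e:crude},
\[
\nu(S_v\in I)\lesssim A(v)\cE+\nu(S_{v'}\in I)\lesssim A(v)\cE+t^{10}A(v')\big(\cE+\rme^{-\alpha a}\rho\big)\lesssim A(v)\big(\cE+\rme^{-\alpha a}\rho\big)\,.
\]
On $I$ we bound $\chi_2$ by $t$. The rest of its support is covered by $O(\log t)$ intervals as in~\eqref{e:near} and their reflections, on which $\chi_2\lesssim\log t$. Since $Kt\rme^{-\alpha a}\lesssim1/t$, the lemma follows.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{t:F}}
\label{ss:concl}
\begin{proof}[Proof of Proposition~\ref{p:ub}]
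\emph{Step 1: the test sees a positive fraction of the contacts.} By~\eqref{e:hel},
\[
\rho\lesssim\nu\big(\sfP_k1_{[-b,b]}(S_k)\big)+A(k)\cE\,.
\]
The function $\sfP_k1_{[-b,b]}$ is $O(\gamma_k)$ on $[-\alpha k,\alpha k]$. At $\pm(\alpha k+\zeta)$ with $\zeta\ge0$, it is $O(k^{-1/2}A(k)^{-1}\rme^{-\alpha\zeta-2\zeta/\sqrt k})$. Apply Lemma~\ref{l:bw} with $R=\sqrt k$, and then Lemma~\ref{l:flat} on unit intervals. This gives
\[
\rho\lesssim\nu\big(\gamma_k(S_k);\ |S_k|\le\alpha k+\sqrt k,\ \osc_kH_k\le M_0\big)+K^{1/2}\cE_K\,.
\]
By~\eqref{e:test} and~\eqref{e:hel}, it follows that $\rho\lesssim\nu(T)/A(k)+K^{1/2}\cE_K$.

Let $v:=\lfloor t^2\rfloor$, and let $\cN$ be the number of contacts in the disc $U$ of radius $r(v+1)/5$. Sum the last bound over $\cX_k\cap B_{v+1}$. Since $Y_{v+1}\lesssim\cN\lesssim A(v)$, \eqref{e:null} and~\eqref{e:hel} give
\begin{equation}
\label{e:step1}
A(v)\rho\lesssim\nu(\cN\wedge K)+K^{1/2}A(v)\cE_K\lesssim\nu^{v+1}(\cN\wedge K)+KA(v)\cE_K\,.
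\end{equation}

\emph{Step 2: the truncated number of contacts.} Write $H:=H_{v+1}$. If $x\in U$ and $|H(x)|\ge y_0$, then $\bfE^{v+1,H}\delta_x\lesssim\chi_1(H(x))/A(v)$, because $\phi(x)$ has variance $v+O(1)$ and $v\asymp a^2$.

Suppose instead that $|H(x_0)|<y_0$ for some site $x_0\in U$, and that $\osc_{v+1}H\le t$. The value $H(x_0)$ is an average of $H$ over the sites within distance $r(v+1)/20$ of $x_0$, with weights $O(1/A(v))$. We claim that the corresponding average of $\chi_2(H)$ is at least $1/5$. This is clear if $|H(x_0)|\le y_0-2t$. Otherwise $H$ has constant sign at these sites and $\chi_2(H)\ge\frac15(y_0+1-|H|)$ there, which proves the claim.

With $\chi:=\chi_1+K\chi_2$, we conclude that
\begin{equation}
\label{e:step2}
\bfE^{v+1,H}(\cN\wedge K)\lesssim\frac1{A(v)}\sum_{|x|\le r(v+1)/4}\chi(H(x))+K1_E\,,
\end{equation}
where $E:=\{\osc_{v+1}H>t,\ |S_{v+1}|\le y_0+\osc_{v+1}H\}$.

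Under $\bfP^{v+1,H}$, the variable $S_v(x)$ is Gaussian with mean $H(x)$ and variance of order one. Each of $\chi_1,\chi_2$ is at least a constant times its value at $y$ on some unit interval containing $y$. Hence $\nu(\chi(H(x)))\lesssim\nu^{v+1}(\chi(S_v(x)))$. Since $\|\chi\|\lesssim Kt$, \eqref{e:hel} and Lemma~\ref{l:chi} bound this by $CA(v)(Kt\,\cE_K+\rho/t)$.

Finally, split $E$ according to the integer $i\ge1$ with $it<\osc_{v+1}H\le(i+1)t$. By Lemma~\ref{l:flat} and~\eqref{e:crude},
\[
\nu(E)\lesssim A(v)\sum_{i\ge1}\Big(\rme^{-ci^2t^2+Cit+Ci^2}(\rho+\cE)+\frac t{i^2}\,\cE_K\Big)\lesssim A(v)\big(t\,\cE_K+\rme^{-ct^2}\rho\big)\,.
\]
Inserting these bounds into~\eqref{e:step2} and~\eqref{e:step1} gives $\rho\lesssim Kt\,\cE_K+\rho/t$. For large $K$ the last term can be absorbed.
\end{proof}

Now take $\mu=\mu_N$ and $K=\lfloor cK_h\rfloor$. If $c$ is small, Proposition~\ref{p:ub} gives $h\rho\le\frac12(\cE+\rme^{-K})$. By~\eqref{e:var},
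\begin{equation}
\label{e:ubfin}
N^{-2}\bbE\log Z_N=h\rho-\cE+o(1)\le\tfrac12\big(\rme^{-K}-\cE\big)+o(1)\,.
\end{equation}
This proves the upper bound in Theorem~\ref{t:F}.

\section{The free energy lower bound}
\label{s:lb}
We introduce a massive trial field and bound the cost of forbidding large clusters (Subsection~\ref{ss:trial}). We then bound the cost of the disorder (Subsection~\ref{ss:dis}) and count contacts (Subsection~\ref{ss:count}).

\subsection{A field without large clusters}
\label{ss:trial}
In this section
\[
v:=\lceil C_3K\rceil\,,\qquad\rme^{\alpha d}:=Kv^{3/2}\,,\qquad y_*:=\alpha v-d\,,\qquad m^2:=1/A(v)\,,\qquad N\ge A(v)^2\,,
\]
where $C_3$ will be chosen in Lemma~\ref{l:dis}. Let $\cL$ be the inverse of the covariance matrix of $\bfP_N$. Let $\pi$ be the Gaussian law on $\Lambda_N$ with constant mean $y_*$ and covariance $G^m:=(\cL+m^2)^{-1}$, extended to the edges by the same bridges as before. It satisfies the FKG inequality. The standard bounds on the massive Green function read
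\begin{equation}
\label{e:Gm}
0\le G^m(x,x')\le\begin{cases}v+C-\fra(x-x')&\text{if }|x-x'|\le10r(v)\,,\\C\rme^{-c|x-x'|/r(v)}&\text{if }|x-x'|\ge r(v)\,.\end{cases}
\end{equation}
Integrating the first bound twice against harmonic measure gives, for $u\le v$ and sites $x'\in D_u(x)\subset\Lambda_N$,
\begin{equation}
\label{e:VarH}
\Var_\pi H^x_u(x')\le v+C-G_{D_u(x)}(x',x')\,.
\end{equation}

Tile $\bbZ^2$ by translates of $B_v$, which we call \emph{boxes}. Cut each box into \emph{cells} along a square grid of mesh $\lfloor r(v-\sqrt v)/2\rfloor$. Call a subset of $\Lambda_N$ \emph{sparse} if it has at most $K\sqrt v$ points in each box and at most $C_2K$ points in each cell. Let $\cG$ be the increasing event that $\{x\in\Lambda_N:\phi(x)\le b\}$ is sparse.

\begin{lem}
\label{l:G}
There is a constant $C_2\geq 1$, not depending on $C_3$, such that $\log\pi(\cG)\ge-CN^2/A(v)$ for large $K$.
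\end{lem}
\begin{proof}
Let $\cG_x$ be the part of the event which concerns the box $B_v(x)$. By FKG, $\pi(\cG)\ge\prod_x\pi(\cG_x)$, and also $\pi(\cG_x)\ge2^{-|B_v|}$. The boxes within distance $2r(v)$ of $\Lambda_N^{\rm c}$ therefore cost $O(Nr(v))$ in total. It remains to show that $\pi(\cG_x)\ge1/2$ for the other boxes. Translate so that $x=0$.

First consider $\bfP^{v,H}$ with $|H(0)-y_*|+\osc_vH\le M$. For $L\ge M$, apply Lemma~\ref{l:mom} with $k=0$, $f(\zeta)=\rme^{\alpha\zeta}1\{\zeta\le b\}$ and
\[
\rme^{\alpha s(u)}:=\rme^{\alpha L}K\min\big\{t^2(1+u/t^2)^{7/4},\ v^{3/2}\big\}\,.
\]
Then $0\le z_*\le2L$. Splitting the sum at $j=v/2$, we see that~\eqref{e:m1} is at most
\[
C_ML\rme^{-\alpha L}\sum_{j=0}^v\Big(v^{3/2}t^{-2}(1+j/t^2)^{-7/4}+1\Big)(1+v-j)^{-3/2}\le C_ML\rme^{-\alpha L}\,.
\]
Outside the event in~\eqref{e:m1}, $W_x=1\{\phi(x)\le b\}$. By~\eqref{e:m2}, the mean of $\sum_xW_x$ is at most $C_LKt$, which is $o(K\sqrt v)$. By~\eqref{e:m3}, the pairs in a common cell contribute to $\bfE^{v,H}\sum W_xW_{x'}$ at most $C_L$ times
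\[
Kt+K^2t^{-2}\sum_{j\le v/2}(1+j/t^2)^{7/4-3}+K^2t^2\sum_{v/2<j\le v-\sqrt v}(v-j)^{-3/2}\lesssim K^2\,.
\]
By Markov's inequality, $\bfP^{v,H}(\cG_0^{\rm c})$ is as small as we wish once $L$ and then $C_2$ are large.

Let $\pi^v$ be obtained from $\pi$ by resampling the field in $D_v$ according to $\bfP^{v,H_v}$. By~\eqref{e:VarH} and the gradient bound, $|H_v(0)-y_*|+\osc_vH_v$ is tight under $\pi$. So $\pi^v(\cG_0^{\rm c})$ can be made arbitrarily small as well. Given the field outside $D_v$, the density of $\pi$ with respect to $\pi^v$ is proportional to $\rme^{-V}$, where $V:=\frac{m^2}2\sum_{x\in D_v}(\phi(x)-y_*)^2$. By Jensen's inequality and~\eqref{e:VarH},
\[
\Ent(\pi|\pi^v)\le\pi^v(V)-\pi(V)\le\frac{m^2}2\sum_{x\in D_v}\Var_\pi H_v(x)+\frac{m^4}2\tr G_{D_v}^2\lesssim1\,.
\]
The entropy inequality now gives $\pi(\cG_0^{\rm c})\le C/\log(1/\pi^v(\cG_0^{\rm c}))\le1/2$.
\end{proof}

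\subsection{The cost of the disorder}
\label{ss:dis}
The next lemma is a form of the replica coupling inequality of Guerra and Toninelli~\cite{GT,Ton}. It is proved in Appendix~\ref{s:rep}.
\begin{lem}
\label{l:rep}
There are $C,\lambda$, depending only on the law of $\xi_0$, such that for any two independent copies $\delta,\delta'$ of a random element of $\{0,1\}^{\Lambda_N}$,
\[
\bbE\log\bfE\prod_x\xi_x^{\delta_x}\ge-C\log\bfE\exp\Big(\lambda\sum_x\delta_x\delta'_x\Big)\,.
\]
\end{lem}

Let $Z_\pi:=\pi(\prod_x\xi_x^{\delta_x})$.
\begin{lem}
\label{l:dis}
If $C_3$ is large enough, then $\bbE\log Z_\pi\ge-CN^2/A(v)$ for large $K$.
\end{lem}
\begin{proof}
We restrict $Z_\pi$ to $\cG$ and apply Lemma~\ref{l:rep} to $\pi(\cdot\,|\,\cG)$. In view of Lemma~\ref{l:G}, it suffices to show that for every sparse set $\cS$,
\begin{equation}
\label{e:ovl}
\log\pi\big(\rme^{\lambda|\cS\cap\{\phi\le b\}|}\,\big|\,\cG\big)\lesssim N^2/A(v)\,.
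\end{equation}
By FKG we may drop the conditioning.

Call a set \emph{thin} if it has at most one point in each cell and at most $\lceil\sqrt v\rceil$ points in each box. Every $\cS'\subset\cS$ contains a thin set $\cS''$ with $|\cS'|\le C_2K|\cS''|$. By~\eqref{e:Gm}, $\sum_{x'\in\cS''}G^m(x,x')\lesssim v$ for each $x\in\cS''$. A Gaussian tail bound for $\sum_{\cS''}\phi$ therefore gives
\[
\pi(\phi\le b\text{ on }\cS'')\le\rme^{-c_2v|\cS''|}\,,
\]
where $c_2>0$ does not depend on $C_3$. Choose $C_3:=(\lambda C_2+1)/c_2$. Summing over the thin subsets of $\cS$,
\[
\pi\big(\rme^{\lambda|\cS\cap\{\phi\le b\}|}\big)\le(1+\rme^{-K})^{|\cS|}\,.
\]
As $|\cS|\lesssim K\sqrt v\,N^2/A(v)$, this proves~\eqref{e:ovl}.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{t:F}}
\label{ss:count}
Let $\bfQ_\pi$ be the planted law built from $\pi$, and let $\mu:=Z_\pi^{-1}\bfQ_\pi$. This law has $\omega$-marginal $\bbP$, and by Lemma~\ref{l:dis},
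\begin{equation}
\label{e:entpi}
\Ent(\mu|\bfQ_\pi)=-\bbE\log Z_\pi\lesssim N^2/A(v)\,.
\end{equation}
The eigenvalues of $\cL$ satisfy $\lambda_{ij}\gtrsim(i^2+j^2)/N^2$ for $1\le i,j\le N$. A Gaussian computation gives
\[
\log\pi\Big(\frac{\rmd\pi}{\rmd\bfP_N}\Big)\le\frac12\sum_{i,j}\log\Big(1+\frac{m^4}{\lambda_{ij}^2}\Big)+y_*^2\langle1,\cL1\rangle\lesssim\frac{N^2}{A(v)}\,.
\]
By the entropy inequality, $\Ent(\mu|\bfQ_N)$ is at most the left side above plus $2\Ent(\mu|\bfQ_\pi)$. Hence $\cE\lesssim1/A(v)$.

Let $n$ be a large constant integer and $v':=v-n$. By~\eqref{e:Gm} and~\eqref{e:VarH}, along any translate of $\cX_v$ in $\Lambda_N'$, the $\pi$-covariance matrix of the variables $S_{v'}(x)$ has row sums $O(n)$. From~\eqref{e:quad}, \eqref{e:entpi} and the entropy inequality we get $\nu((S_{v'}-y_*)^2)\lesssim n$. So there is $d'=d+O(n)$ with
\[
\nu\big(\zeta_{v'}\in[-d',-d'+1]\big)\gtrsim n^{-1/2}\,.
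\]
On the other hand, $A(v')\cE\lesssim\rme^{-\pi n}$. Fixing $n$ large, we deduce from~\eqref{e:sharp} that
\[
A(v)\rho\gtrsim d\,\rme^{\alpha d}v^{-3/2}\asymp K\log K\,.
\]
Thus~\eqref{e:var} gives $\bbE\log Z_N\ge(chK\log K-C)N^2/A(v)$. Take $K:=\lceil C'K_h\rceil$ with $C'$ large. We obtain, for small $h$,
\begin{equation}
\label{e:finite}
\bbE\log Z_N\ge\rme^{-CK_h}N^2\qquad\text{for all }N\ge\rme^{CK_h}\,.
\end{equation}
This completes the proof of Theorem~\ref{t:F}.\qed

\section{The height of the field}
\label{s:height}
We prove the two halves of Theorem~\ref{t:H} separately.

\subsection{The field is high}
Take $\mu=\mu_N$ and $K=\lfloor cK_h\rfloor$ as in~\eqref{e:ubfin}. By~\eqref{e:finite}, the left side of~\eqref{e:ubfin} is positive. So for large $N$ we have $\cE\le2\rme^{-K}$ and, by Proposition~\ref{p:ub}, $\rho\lesssim Kt\rme^{-K}$. For $v:=K/10$,
\[
\sfP_v1_{[-v,v]}\le1_{[-2v,2v]}+2\rme^{-v/2}\lesssim\sqrt v\,\rme^{2v}\,\sfP_v1_{[-b,b]}+\rme^{-v/2}\,.
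\]
Applying~\eqref{e:hel} twice,
\[
\nu(|\phi(0)|\le v)\lesssim\sqrt v\,\rme^{2v}\big(\rho+A(v)\cE\big)+\rme^{-v/2}\lesssim\rme^{-K/20}\,.
\]
This is the lower half of Theorem~\ref{t:H}.

\subsection{The field is not too high}
Let $\mathcal C$ be the union of the contact set and the outer boundary of $\Lambda_N$.
\begin{lem}
\label{l:dom}
If $x_0\in\mathcal C$, $R\ge2$ and $|x-x_0|\le R$, then for $s\ge0$,
\[
\mu_N\big(|\phi(x)|>C\log R+s\,\big|\,\omega,\mathcal C\big)\le4\rme^{-cs^2/\log R}\,.
\]
\end{lem}
\begin{proof}
Condition further on $\phi(x_0)$ and on which of $(-\infty,-b)$, $[-b,b]$, $(b,\infty)$ contains each $\phi(x')$. The field becomes a DGFF on $\Lambda_N\setminus\{x_0\}$, conditioned to lie in given intervals. By FKG, such a law increases stochastically with the boundary values and with the endpoints of the intervals.

Let $f:=C(1+\fra(\cdot-x_0))$. The field is therefore dominated by the DGFF with boundary values $f$, conditioned to be at least $b$ everywhere. Before conditioning, this DGFF has mean $f$ and variance at most $2\fra(\cdot-x_0)$. For large $C$, a union bound shows that the conditioning event has probability at least $1/2$. The claim follows from a Gaussian tail bound and symmetry.
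\end{proof}

Fix $x\in\Lambda_N$ and let $R_x$ be its $\ell^\infty$-distance to $\mathcal C$. Let $R\ge R_0:=\lceil\rme^{C'K_h}\rceil$ be an integer, with $C'$ large. On the event $\{R<R_x\le2R\}$, the square $Q$ of radius $R$ about $x$ lies in $\Lambda_N$ and contains no contact. By Lemma~\ref{l:dom}, we also have $|\phi|\le R^{1/8}$ on $\partial Q$, except with probability $O(1/R)$.

Given the disorder and such boundary values $\psi$, the probability that $Q$ contains no contact is at most $1/Z_Q^\psi$. Here $Z^\psi_Q$ is the partition function in $Q$ with boundary values $\psi$. The density of the DGFF with boundary values $\psi$ with respect to the one with zero boundary values is $\rme^{\ell(\phi)-c_\psi}$, where $\ell$ is linear and $c_\psi\lesssim R\max|\psi|^2$. The pinned measure with zero boundary values is symmetric, so Jensen's inequality gives
\[
Z_Q^\psi\ge Z_Q^0\,\rme^{-CR^{5/4}}\,.
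\]
By~\eqref{e:finite}, $\bbE\log Z_Q^0\ge R^{7/4}$. By the Efron--Stein inequality, $\Var\log Z^0_Q\lesssim R^2$. Hence $\log Z_Q^0\ge R^{3/2}$, except with probability $O(R^{-3/2})$.

Altogether $\mu_N(R<R_x\le2R)\lesssim1/R$. Summing over $R=2^iR_0$ gives $\mu_N(R_x>R_0)\lesssim1/R_0$. Lemma~\ref{l:dom}, with $R=2R_0$ and $s=K_h$, now shows that $\mu_N(|\phi(x)|>CK_h)\le\rme^{-cK_h}$. This completes the proof of Theorem~\ref{t:H}.\qed

\appendix
\section{Moment estimates under a barrier}
\label{s:mom}
We prove Lemma~\ref{l:mom} by the first and second moment scheme familiar from the study of the maximum~\cite{BDZ,BL}. All expectations refer to $\bfP^{v,H}$.

\emph{Step 1: the killed walk.} Under $\bfW$, start $z_u$ at $z\ge0$. We claim that the probability that it stays nonnegative for an integer time $n$ and ends in $[z',z'+1]$ is at most
\begin{equation}
\label{e:ker}
C\min\big\{(1+z')^2\kappa(z,n),\ (1+z)^2\kappa(z',n)\big\}\,.
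\end{equation}
On any interval of length $n$, the function $s$ is within $2\log(1+\wedge_i)$ of its chord. So~\eqref{e:ballot} bounds the probability by $C(1+z)(1+z')(1+n)^{-3/2}$, which gives the first bound if $n\ge z^2$. If $n<z^2$, the first bound is trivial when $z'\ge z/3$ or $z$ is bounded. In the remaining case the Brownian motion must travel at least $z/2$. This gives an extra factor $\rme^{-z^2/8n}$, which suffices. The second bound is symmetric.

By~\eqref{e:gir}, \eqref{e:ker} and the assumption on $f$, for $k<j\le v$,
\begin{equation}
\label{e:branch}
A(j-k)\,\bfE\big[W_x^{j}\,\big|\,z_{j-1}(x)=z\big]\lesssim\rme^{\alpha s(j)}\rme^{-\alpha z}(1+z)^2\kappa(t,j-k)1\{z\ge0\}\,.
\end{equation}
Here $W_x^j\ge W_x$ is defined with the barrier imposed only on $[k,j-1]$. Taking $j=v$ proves~\eqref{e:m2}, since $z_{v-1}(x)-z_*$ has bounded mean and variance.

\emph{Step 2: nearby paths.} For $x\in B_v$ and $j_0\le j\le v-1$, put $j^+:=\min(j+2,v-1)$ and
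\[
\Xi:=|S_{v-1}(x)-H(0)|+\sup|S_u(x')-S_{j^+}(x)|\,.
\]
The supremum is over $x'\in B_v$ with $|x'-x|\le r(j+1)$ and over $j-j_0\le u\le\min(j+1,v-1)$. If $j^+=j+2$ then $D_u(x')\subset D_{j^+}(x)$. Hence, by~(I), the pair $(\Xi,S_{v-1}(x))$ is always independent of the increments of $S(x)$ on $[j^+,v-1]$.

The function $\Gamma(x,z):=G_{D_v}(x,z)+\fra(z-x)$ is harmonic in $z$ and equals $v+O(1)$. We have $\Cov(\phi(z),S_u(x))=\Gamma(x,z)-\max\{\fra(z-x),u\}$. From this and the gradient bounds for $\Gamma$ and $\fra$,
\[
\Var\big(S_u(x')-S_{u'}(x'')\big)\lesssim|u-u'|+|x'-x''|/r(j)
\]
in the above range. By Dudley's bound and the Borell--TIS inequality, $\Xi$ has uniformly Gaussian tails.

Let $\Omega$ be the event that $z_u(x)\ge0$ on $[j^+,v-1]$ if $j+2\le v-1$, and the whole space otherwise. Condition on $(\Xi,S_{v-1}(x))$ and apply~\eqref{e:gir} and~\eqref{e:ker}. Changing the first argument of $\kappa$ by $O(1+\Xi)$ changes $\kappa$ by at most a polynomial factor in $\Xi$. Thus, for any fixed $C'$,
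\begin{equation}
\label{e:trunk}
A(v-j)\,\bfE\big[\rme^{C'\Xi-3\alpha z_{j^+}(x)/2};\,\Omega\big]\lesssim\theta_j\,.
\end{equation}
For $j+2>v-1$ this follows directly from $\rme^{-3\alpha z_*/2}\lesssim\theta_j$.

\emph{Step 3: proof of~\eqref{e:m1}.} On the event in~\eqref{e:m1}, let $j\in[j_0,v-2]$ be the largest integer such that $z_u(x')\le0$ for some $x'\in B_v$ and $u\in[j,j+1]$. If there is none, set $j=j_0$. Cover $B_v$ by $O(A(v-j))$ discs of radius $r(j+1)$ centered in $B_v$. For one of the centers $x$, both $\Omega$ and $z_{j^+}(x)\le\Xi+C$ hold. Summing~\eqref{e:trunk} over $j$ gives~\eqref{e:m1}.

\emph{Step 4: proof of~\eqref{e:m3}.} There are $O(A(v-j)A(j-k)^2)$ pairs $x,x'$ in the sum. For each of them, $W_xW_{x'}\le1_\Omega W^j_xW^j_{x'}$. The sets $D_{j-1}(x)$ and $D_{j-1}(x')$ are disjoint, and $\Omega$ is determined by the field outside them. Condition on this field and apply~\eqref{e:branch} to both points. We have $(1+z)^2\rme^{-\alpha z}1\{z\ge0\}\lesssim\rme^{-3\alpha z/4}$, and both $z_{j-1}(x)$ and $z_{j-1}(x')$ are at least $z_{j^+}(x)-\Xi-C$. Now~\eqref{e:trunk} gives~\eqref{e:m3}.\qed

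\section{Replica coupling}
\label{s:rep}
We prove Lemma~\ref{l:rep}. For $s\in[0,1]$, let $\xi^s_x$ equal $\xi_x$ with probability $s$ and $1$ otherwise, independently for each $x$. Put
\[
\Psi(s,\lambda):=\bbE\log\bfE\Big[\rme^{\lambda\sum_x\delta_x\delta'_x}\prod_x(\xi^s_x)^{\delta_x+\delta'_x}\Big]\,.
\]
Write $\langle\cdot\rangle$ for the associated Gibbs average, and $\langle\cdot\rangle_x$ for this average with $\xi^s_x$ replaced by $1$. Let $\mathcal O:=\sum_x\bbE\langle\delta_x\delta'_x\rangle_x$. If $\xi^s_x\ge1$, then $\langle\delta_x\delta'_x\rangle\ge\langle\delta_x\delta'_x\rangle_x$. Hence $\partial_\lambda\Psi\ge\bbP(\xi_0\ge1)\,\mathcal O$. By Jensen's inequality,
\[
\partial_s\Psi=\sum_x\bbE\log\big\langle\xi_x^{\delta_x+\delta'_x}\big\rangle_x\le\Var(\xi_0)\,\mathcal O\le C'\partial_\lambda\Psi\,.
\]
It follows that $\Psi(s,1)\le\Psi(0,1+C')$ for all $s\in[0,1]$.

We also have $\bbE\log(1+(\xi_0-1)p)\ge-Cp^2$ for $p\in[0,1]$. For $p\le1/2$ this follows from $\log(1+u)\ge u-u^2$, and for $p>1/2$ from concavity and $\bbE|\log\xi_0|<\infty$. At $\lambda=0$ the two copies are independent under $\langle\cdot\rangle_x$. Using convexity in $\lambda$, we get
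\[
-\partial_s\Psi(s,0)\lesssim\mathcal O\lesssim\partial_\lambda\Psi(s,0)\le\Psi(s,1)-\Psi(s,0)\le\Psi(0,1+C')-\Psi(s,0)\,.
\]
Since $\Psi(0,0)=0$, Gronwall's lemma gives $-\Psi(1,0)\le C\Psi(0,1+C')$. This is the claim, with $\lambda=1+C'$.\qed

\end{document}
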